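\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[CR-diffeomorphisms of closed hypersurfaces]{Regularity of CR-diffeomorphisms between closed real-analytic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the analyticity problem for CR-diffeomorphisms of closed, Levi-nonflat, real-analytic CR-manifolds of dimension three. We prove that a smooth CR-diffeomorphism is analytic, with no Fuchsian or finite type condition, unless the manifold is generically spherical and contains an elliptic curve of a special kind. The exception does occur: one smooth pseudoconvex CR-structure on $S^2\times S^1$ carries a continuum of inequivalent real-analytic structures. In all cases a CR-diffeomorphism is determined by its Taylor series at one point. This last property fails in dimension seven.
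\end{abstract}

\maketitle

\section{Introduction}

One of the basic questions of CR-geometry is whether a smooth CR-diffeomorphism between real-analytic hypersurfaces has to be analytic. For Levi-nondegenerate hypersurfaces a positive answer is contained in the work of Cartan \cite{Ca}, Chern--Moser \cite{CM}, Pinchuk \cite{Pi} and Lewy \cite{Le}. Baouendi--Jacobowitz--Treves \cite{BJT} extended it to all finite type hypersurfaces in $\C^2$. The book \cite{BER} gives an account of the subject.

Through a point of infinite type, a Levi-nonflat hypersurface in $\C^2$ contains a complex curve $X$. Here analyticity holds if the Levi form vanishes only to first order along $X$ (Ebenfelt \cite{E}), or if the map extends holomorphically to one side (Ebenfelt--Huang \cite{EH}). The conjecture of Ebenfelt and Huang that it always holds was disproved by Kossovskiy--Lamel \cite{KL}, following the discovery of divergent formal equivalences by Kossovskiy--Shafikov \cite{KS}. Later, Kossovskiy--Lamel--Stolovitch \cite{KLS} proved that formal equivalences are multisummable. Ebenfelt--Kossovskiy--Lamel \cite{EKL} asked for the optimal class of hypersurfaces for which analyticity survives, and proved analyticity under a \emph{Fuchsian type} condition, which requires part of a jet of the defining function to vanish.

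The counterexamples just mentioned are germs, in which $X$ is a disc. In a closed manifold $X$ is compact, and neither the counterexamples nor the positive results decide the problem. In particular, they leave open whether the real-analytic structure of a closed Levi-nonflat CR-manifold is determined by its smooth CR-structure. The purpose of this paper is to answer this question in dimension three.

We now describe the setting. A real-analytic CR-manifold $M$ of dimension three is a hypersurface in a complex surface $S$ \cite{AF}. We always assume that $M$ is connected and Levi-nonflat, and \emph{smooth} means $C^\infty$. We call $M$ \emph{generically spherical} if it is locally equivalent to the sphere at its Levi-nondegenerate points. By analyticity of Cartan's curvature, it is enough that this hold near one point.

\begin{definition}\label{serre}
A compact connected complex curve $X\subset M$ is \emph{of Serre type} if it is elliptic, its normal bundle in $S$ has order at most two, and its Ueda type \cite{U} is finite.
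\end{definition}

The last condition says that $X$ is not a (possibly multiple) fiber of a fibration. The name refers to the curve at infinity in Serre's compactification of $\C^*\times\C^*$; see \cite{LTT,LTV}. Our main regularity result is the following.

\begin{theorem}\label{main}
Let $M,M^*$ be real-analytic Levi-nonflat hypersurfaces in complex surfaces, and let $X\subset M$ be a compact connected complex curve. Let $H$ be a smooth CR-diffeomorphism from a neighborhood of $X$ in $M$ onto an open subset of $M^*$. Then $H$ is analytic near $X$, unless $M$ is generically spherical and $X$ is of Serre type.
\end{theorem}

In a closed manifold the infinite type points form a finite union of compact curves. Combining Theorem \ref{main} with \cite{BJT}, we obtain

\begin{corollary}
Let $M$ be closed. Assume that its Cartan curvature is nonzero at some point, or that $M$ contains no curve of Serre type. Then every smooth CR-diffeomorphism of $M$ onto a real-analytic CR-manifold is analytic.
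\end{corollary}

The exception cannot be removed, so the Ebenfelt--Huang conjecture fails even for closed pseudoconvex manifolds.

\begin{theorem}\label{example}
There are pseudoconvex, Levi-nonflat, real-analytic CR-structures $M_a$, $a\geq0$, on $S^2\times S^1$ such that any two are smoothly CR-diffeomorphic, but no two are analytically CR-diffeomorphic.
\end{theorem}

Nevertheless, one consequence of analyticity holds without exception.

\begin{theorem}\label{unique}
Two smooth CR-diffeomorphisms between closed, connected, Levi-nonflat, real-analytic CR-manifolds of dimension three coincide if they have the same Taylor series at one point.
\end{theorem}

\begin{remark}
Compactness is needed here. The equation $\im w^{-2}=\im\bigl(ze^{i\im w^{-2}}\bigr)$ has a real-analytic Levi-nonflat branch tangent to $\{\im w=0\}$ at the origin. This germ has the smooth automorphism $(z,w)\mapsto(z+e^{-1/w^2},w)$.
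\end{remark}

The dimension matters as well.

\begin{theorem}\label{seven}
There is a closed, connected, holomorphically nondegenerate, real-analytic CR-manifold of hypersurface type and dimension seven with a nontrivial smooth CR-automorphism that is the identity on an open set.
\end{theorem}

We do not describe all the real-analytic structures that occur along a curve of Serre type, and we do not know what happens to Theorem \ref{unique} in dimension five.

The proof of Theorem \ref{main} begins with two ideas from \cite{KLS,EKL}: a CR-map is governed by a singular ODE, and the formal solutions of this ODE are multisummable. In Section 3 we deduce that a non-analytic map produces a formal symmetry of $M$ with an exponential factor, defined along all of $X$. In Section 4 we show that such a symmetry forces the exceptional case. The last step uses the normal forms of Loray--Thom--Touzet \cite{LTT}. Section 5 contains the examples. The first of them combines the use of the Stokes phenomenon for spherical hypersurfaces, as in \cite{KS,KL}, with the fact that neighborhoods of elliptic curves carry \'Ecalle--Voronin moduli \cite{LTT,LTV}.

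\section{Preliminaries}

\subsection{Hypersurfaces containing a complex curve}\label{charts}
A complex curve $X\subset M$ is nonsingular, and the nearby points of $M\setminus X$ have finite type. Every point of $X$ lies in an \emph{adapted chart} $(z,w=u+iv)$, with $z$ in a disc $\Delta$, in which $X=\{w=0\}$ and $M$ is given by
\[
v=u^m\varphi(z,\bar z,u),\qquad \varphi_0:=\varphi(\cdot,\cdot,0)\ \text{ not harmonic}
\]
(see \cite[Section 2]{EKL}). The integer $m\geq1$ is the order of vanishing of the Levi form along $X$, so smooth CR-diffeomorphisms preserve it. For $m=1$ they are analytic \cite{E}. \emph{From now on $m\geq2$.} The complexification $M^\C$ has the equation
\begin{equation}\label{MC}
w=\tau+\tau^m\theta(z,\chi,\tau),\qquad \theta_0:=\theta(\cdot,\cdot,0)=2i\varphi_0 .
\end{equation}

Let $H=(f,g)$ be a smooth CR-diffeomorphism written in adapted charts. A smooth CR-function is holomorphic on $X$, and it is divisible by $w$ if it vanishes there. So we may expand $g$ in powers of $w$ with coefficients holomorphic in $z$. Since $\im g=O(u^m)$, the first $m$ coefficients are real, hence constant. Thus
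\begin{equation}\label{form}
g=g_0(w)+w^mh,
\end{equation}
where $h$ is a smooth CR-function and $g_0$ is a real polynomial of degree less than $m$, with $g_0(0)=0\neq g_0'(0)$.

This applies to changes of adapted charts. Composing the polynomials $g_0$ along loops gives a representation of $\pi_1(X)$ by real diffeomorphism germs modulo $w^m$, which we call the \emph{holonomy}. A change with $g_0'(0)=1$ replaces $\varphi_0$ by $\varphi_0+\im h(z,0)$. Hence, if all holonomy elements are tangent to the identity, we can scale the charts so that
\[
\omega:=i\pa\bar\pa\varphi_0
\]
is a globally defined, nonzero, real-analytic $2$-form on $X$.

\subsection{Maps and symmetries at finite type points}
Besides \cite{BJT}, we use the following known facts.

\smallskip
(P1) Let $N_s,N_s^*\subset\C^2$ be Levi-nondegenerate real-analytic hypersurfaces depending analytically on parameters $s$, with $p\in N_s$. Consider local equivalences $(N_s,p)\to N_s^*$ with $2$-jet $\Lambda$ at $p$. Those for which $(s,\Lambda)$ is close to the data of a given equivalence are expressed, on a fixed neighborhood of $p$, by one holomorphic function of the point and of $s,\Lambda,\bar\Lambda$. This follows from the canonical parallelism \cite{CM}, which depends analytically on $s$.

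\smallskip
(P2) At a Levi-nondegenerate point the algebra of infinitesimal automorphisms has dimension at most three, unless the hypersurface is spherical \cite{Ca}.

\smallskip
(P3) At a point of odd type $\ell\geq3$ the isotropy algebra has dimension at most one. If it is nonzero, it has a generator acting on the tangent space with eigenvalues $1,1,\ell$ \cite{Ko}.

\smallskip
(P4) (Chirka's lemma, see \cite{CR}.) Let $D_1,D_2$ be discs and $\psi:\overline{D}_1\to D_2$ a continuous function. A function holomorphic in a connected neighborhood of $\operatorname{graph}\psi\cup(\pa D_1\times\overline D_2)$ extends holomorphically to $D_1\times D_2$.

\subsection{Differential equations with an irregular singularity}
Consider a system
\begin{equation}\label{ode}
w^my'=F(w,y),\qquad F \text{ holomorphic near }(0,y_0),\quad F(0,y_0)=0.
\end{equation}
It becomes regular in the variable $W$ after the substitution $w=t+t^mW$. Hence for each $C$ there is a map $\Phi$, holomorphic near $\{|W|\leq C\}\times\{(0,y_0)\}$, such that solutions near $y_0$ satisfy
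\begin{equation}\label{flow}
y(t+t^mW)=\Phi(W,t,y(t)).
\end{equation}
In particular, a smooth solution on the real axis with $y(0)=y_0$ extends holomorphically, with the same asymptotic series, to the germ of every \emph{cusp} $\{|\im w|<C|w|^m\}$. We need two further facts.

\smallskip
(D1) Formal power series solutions of \eqref{ode} are multisummable \cite{Br}. Such a series has a canonical sum in all but finitely many directions, holomorphic in a sector and asymptotic to the series. Summation commutes with differentiation, with substitution into holomorphic functions, and with convergent changes of the variable having positive derivative at $0$. If the series diverges, there is a direction whose two lateral sums differ on a sector containing it \cite{MR}.

\smallskip
(D2) (Hukuhara--Turrittin.) Let $A(w)$ have an asymptotic power series in a sector, or be smooth on a closed half-line. On narrow subsectors, respectively on the half-line, the system $w^m\delta'=A\delta$ has a fundamental matrix asymptotic to a formal one \cite{W,Ma}. Thus each solution is a finite sum of terms
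\begin{equation}\label{terms}
e^{Q(w)}w^\lambda(\log w)^jc(w).
\end{equation}
Here $c$ has an asymptotic series in $w^{1/n}$ for some $n$, and $Q$ is a polynomial in $w^{-1/n}$ without constant term, with a pole of order at most $m-1$.

\smallskip
Fix a ray. The \emph{leading part} of a nonzero solution is the formal sum of the terms \eqref{terms} for which $\re Q$ is largest on the ray. It is a nonzero formal solution. Expansions of this kind are unique, because distinct functions $e^{iP(t^{-1/n})}t^{i\nu}$, with $P$ a real polynomial, $P(0)=0$ and $\nu\in\R$, are orthogonal in the mean for $dt/t$ as $t\to0^+$.

\section{The singular ODE of a CR-map}

\subsection{Parametrization of the map}
We first express $H$ through a solution of \eqref{ode} near an arbitrary point of $X$. For formal maps, related reductions are made in \cite{KLS,EKL}.

\begin{lemma}\label{param}
Every point of $X$ lies in an adapted chart for which there are a point $z_0\in\Delta$, a smooth solution $y$ of a system \eqref{ode}, and holomorphic maps $\Psi,\wt\Psi,R$ such that, in the notation \eqref{form},
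\begin{gather}
(f,h)(z,w)=\Psi(z,w,y(w)),\qquad (\bar f,\bar h)(\chi,\tau)=\wt\Psi(\chi,\tau,y(\tau)),\label{rep}\\
y(t)=R\bigl(t,\,j^2(f,h)(z_0,t),\,j^2(\bar f,\bar h)(\bar z_0,t)\bigr).\label{rec}
\end{gather}
\end{lemma}

\begin{proof}
Take small adapted charts in the source and the target. Choose $z_0$ close to the given point, with $(\varphi_0)_{z\bar z}(z_0)\neq0$. After a change of the variable $w$ alone we have $\varphi(z_0,\bar z_0,u)=0$.

\emph{Step 1: near $z_0$.} For real $t$, the substitution $w=t+t^mW$ turns $M$ into
\[
N_t:\quad \im W=(1+t^{m-1}\re W)^m\,\varphi(z,\bar z,t+t^m\re W).
\]
This family is analytic at $t=0$ and Levi-nondegenerate at $(z_0,0)$. Define $N_t^*$ in the same way. Put $\nu(t)=\re h(z_0,t)$, $t^*=\re g(z_0,t)=g_0(t)+t^m\nu(t)$, and
\[
H_t(z,W)=\Bigl(f,\ \frac{g-t^*}{(t^*)^m}\Bigr)(z,t+t^mW).
\]
Note that $t^*/t$ is a nonvanishing holomorphic function of $(t,\nu)$. By \eqref{form}, the CR-diffeomorphisms $H_t:N_t\to N^*_{t^*}$ form a smooth family, including at $t=0$. Let $\Lambda(t)$ be the $2$-jet of $H_t$ at $(z_0,0)$, and let $y=(\nu,\Lambda,\bar\Lambda)$. Then \eqref{rec} holds, and by (P1)
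\begin{equation}\label{Ht}
H_t(z,W)=\Psi_0(z,W,t,y(t))
\end{equation}
on a fixed neighborhood of $(z_0,0)$, with $\Psi_0$ holomorphic.

Denoting the second component of $H_t$ by $H_t^2$, we have
\[
\frac{dt^*}{dt}=\Bigl(\frac{t^*}{t}\Bigr)^m\re\pa_WH_t^2(z_0,0),\qquad
t^m\nu'=\frac{dt^*}{dt}-g_0'(t)-mt^{m-1}\nu.
\]
Both are holomorphic functions of $(t,y)$. The operator $t^m\pa_t-(1+mt^{m-1}W)\pa_W$ annihilates functions of $(z,t+t^mW)$. Therefore $t^m\pa_tH_t$ is a holomorphic function of $t,y,W,H_t,\pa_WH_t$. Taking $2$-jets and using \eqref{Ht}, we see that $t^m\Lambda'$ is a holomorphic function of $(t,y)$. So $y$ solves a system \eqref{ode}. Setting $W=0$ in \eqref{Ht} and continuing analytically in $t$ gives the first formula of \eqref{rep} for $z$ near $z_0$. The second follows, since $\bar y$ is $y$ with its entries permuted.

\emph{Step 2: outside a finite set.} Let $\tau=w+w^m\bar\theta(\chi,z,w)$. The condition $H(M)\subset M^*$ reads
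\begin{equation}\label{mapping}
\bar g(\chi,\tau)=g+g^m\,\bar\theta^*\bigl(\bar f(\chi,\tau),f,g\bigr).
\end{equation}
Take $\chi$ near $\bar z_0$, subtract $g_0(w)$ and divide by $w^m$. By Step 1 and \eqref{flow}, we get a holomorphic equation $\mathcal E(\chi,z,w,y(w);f,h)=0$ for the unknowns $f,h$. At $w=0$ it is
\[
g_0'(0)\,\bar\theta_0(\chi,z)+\bar h(\chi,0)=h+g_0'(0)^m\,\bar\theta^*_0\bigl(\bar f(\chi,0),f\bigr),
\]
and $(f,h)(z,0)$ solves it for all $z\in\Delta$. At this solution and at $\chi=\bar z_0$, the Jacobian of $(\mathcal E,\mathcal E_\chi)$ with respect to $(f,h)$ is a nonzero multiple of the mixed second derivative of $\bar\theta_0^*$. It is holomorphic in $z$ and nonzero at $z_0$. After shrinking $\Delta$, it vanishes only on a finite set $Z$.

The implicit function theorem gives a solution $\Psi_1(z,w,y)$, holomorphic near $(\Delta\setminus Z)\times\{(0,y(0))\}$. Near $z_0$ we have $(f,h)=\Psi_1(z,w,y(w))$. Since $H$ is analytic on $M\setminus X$, this identity holds on $M$, for small $w$, over every compact subset of $\Delta\setminus Z$.

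\emph{Step 3: filling in.} Choose a circle $\Gamma\subset\Delta\setminus Z$ enclosing $z_0$ and the given point, and a large constant $C$. For small real $t\neq0$, the map $(f,h)(z,t+t^mW)$ is holomorphic near $\Gamma\times\{|W|\leq C\}$ by Step 2. It is also holomorphic near the graph $N_t\cap\{\re W=0\}$. By (P4) it extends to the whole bidisc. Hence \eqref{rep} holds inside $\Gamma$ with
\[
\Psi(z,w,y)=\frac1{2\pi i}\int_\Gamma\frac{\Psi_1(\zeta,w,y)}{\zeta-z}\,d\zeta.\qedhere
\]
\end{proof}

\subsection{Exponential symmetries}
Let $X$ be compact. Passing to a double cover of its neighborhood if necessary, we may assume that all changes of charts have $g_0'(0)>0$. \emph{We keep this assumption until the end of Section 4.}

\begin{definition}
An \emph{exponential symmetry along $X$} is given in each adapted chart by a pair of formal vector fields
\begin{equation}\label{V}
V=e^{Q(w)}w^\lambda(\xi\pa_z+w^m\eta\,\pa_w),\qquad
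\wt V=e^{Q(\tau)}\tau^\lambda(\tilde\xi\pa_\chi+\tau^m\tilde\eta\,\pa_\tau)
\end{equation}
with the following properties.
\begin{itemize}
\item $Q$ is as in \eqref{terms}, with a pole of order $k$, $0<k\leq m-1$.
\item $\xi,\eta$ are power series in $w^{1/n}$ with coefficients holomorphic in $z\in\Delta$, and $\tilde\xi,\tilde\eta$ are similar series in $(\chi,\tau)$. Their constant terms $\xi_0,\eta_0,\tilde\xi_0,\tilde\eta_0$ are not all zero.
\item $V+\wt V$ is tangent to $M^\C$, and the fields in different charts agree.
\end{itemize}
\end{definition}

\begin{proposition}\label{exists}
Suppose that $H$ is not analytic near $X$. Then all holonomy elements are tangent to the identity, and there is an exponential symmetry along $X$. If the Taylor series of $H$ converges along $X$, the symmetry can be chosen so that $e^Q$ tends to $0$ along a real half-line.
\end{proposition}

\begin{proof}
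Cover $X$ by finitely many charts as in Lemma \ref{param}, and let $\hat y$ be the Taylor series of $y$ in each of them. Through \eqref{rep}, the mapping equation \eqref{mapping}, the relation \eqref{rec} and the agreement of $H$ on overlaps become identities for the series $\hat y$. For fixed $z,\chi$ they involve only the operations listed in (D1).

If some $\hat y$ diverges, choose a direction in which its lateral sums differ. In every chart let $y_1,y_2$ be the lateral sums in this direction, and fix a generic ray in their common sector. If all $\hat y$ converge, let $y_1=y$ and let $y_2$ be the sum of $\hat y$. Since $H$ is not analytic, in some chart $y_1\neq y_2$ on a real half-line, and we take this as our ray. By \eqref{rec}, we are in the second case if the Taylor series of $H$ converges. In both cases \eqref{rep} gives two pairs of maps $(H_i,\wt H_i)$ that satisfy all the identities and have the same asymptotic series.

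The difference $\delta=y_1-y_2$ solves
\[
w^m\delta'=A\delta,\qquad A=\int_0^1F_y(w,y_2+s\delta)\,ds.
\]
Consider a chart in which $\delta\neq0$, and let $\hat\delta$ be its leading part. Since $\delta$ is flat, every factor $e^Q$ in $\hat\delta$ tends to $0$ on the ray. The differences $H_1-H_2$ and $\wt H_1-\wt H_2$ are products of $\delta$ with matrices that have asymptotic series. They therefore have leading parts $K,\wt K$, obtained by multiplying $\hat\delta$ by these series. By \eqref{flow}, these expansions remain valid at distance $O(|w|^m)$ from the ray.

By \eqref{rec}, $\hat\delta$ is a linear combination of derivatives of $K$ and $\wt K$, so $(K,\wt K)\neq0$. Its coefficients are holomorphic, so it is nonzero on every overlap. As $X$ is connected, $\delta\neq0$ in every chart. Uniqueness of the expansions shows that $K,\wt K$ agree on overlaps, as vector fields along the formal map, and satisfy the linearization of \eqref{mapping}. Pulling them back by the formal map, we get a nonzero global pair of vector fields whose sum is tangent to $M^\C$. Its components are finite sums of formal terms \eqref{terms} with $Q\neq0$.

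It remains to isolate one term. A change of chart replaces $Q$ by the polar part of $Q\circ g_0$, since the term $w^mh$ changes $Q$ by a bounded amount. So each holonomy element permutes a finite set of nonzero polynomials. It multiplies the top coefficient of $Q$ by $g_0'(0)^{-k}>0$, whence $g_0'(0)=1$. Its action on polar parts is then unipotent, so it fixes each $Q$ of the set.

Scale the charts so that all changes have $g_0'(0)=1$. These changes, and the substitution \eqref{MC}, respect the decomposition according to $Q$ and to $\lambda$ modulo $\frac1n\Z$. They also respect the filtration by powers of $\log w$. Choose one nonzero summand and take the coefficient of the highest power of the logarithm. After adjusting $\lambda$, this is an exponential symmetry.
\end{proof}

\section{Regularity along a compact curve}

In this section $X$ is compact, the holonomy is tangent to the identity, and \eqref{V} is an exponential symmetry.

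\subsection{The tangency equation}
Put $\eps=\tau^mQ'(\tau)$, so that $\ord\eps=m-1-k$. We write $o(\eps)$ for a series of order greater than $\ord\eps$. In particular $\tau^{m-1}=o(\eps)$. On $M^\C$ we have $w/\tau=1+O(\tau^{m-1})$ and $Q(w)-Q(\tau)=\eps\theta+o(\eps)$. Applying $V+\wt V$ to \eqref{MC} gives
\begin{equation}\label{tangency}
e^{\eps\theta}(\eta-\xi\theta_z)=\tilde\eta+\tilde\xi\theta_\chi+o(\eps),
\end{equation}
where $\xi,\eta$ are now evaluated at $(z,\tau)$. Write
\[
Y:=\xi\pa_z+\tilde\xi\pa_\chi=\tau^r\bigl(Y_*+o(1)\bigr),\qquad Y_*\neq0,
\]
with $r=\infty$ if $Y=0$. Putting $\chi=\bar z$, we regard $Y_*$ as a complex vector field on $\Delta$.

\begin{lemma}\label{genus}
We have $r\leq\ord\eps$, and $X$ has genus at most one.
\end{lemma}

\begin{proof}
If $r>\ord\eps$, then $e^{\eps\theta}\eta=\tilde\eta+o(\eps)$, and both $\eta_0$ and $\tilde\eta_0$ are nonzero. Take logarithms at a generic point and apply $\pa_z\pa_\chi$. This gives $(\theta_0)_{z\chi}=0$, which is false.

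Under a change of chart, $\eta$ contributes only $O(w^m)$ to $\xi$. So the $z$-part of $Y_*$ is a holomorphic section of $TX\otimes L$, where the transition functions of $L$ are the limits of $e^{Q_2(w_2)-Q_1(w_1)}$ on $X$. They are exponentials of an additive cocycle, so $\deg L=0$. The same holds for the $\chi$-part on the conjugate curve. One of the two parts is nonzero, so $\deg TX\geq0$.
\end{proof}

If $k<m-1$, then $\ord\eps>0$ and \eqref{tangency} becomes
\begin{equation}\label{slow}
Y\theta=\eta-\tilde\eta+\eps\,\theta_0\,b+o(\eps),\qquad
b:=\eta_0-\xi_0\pa_z\theta_0=\tilde\eta_0+\tilde\xi_0\pa_\chi\theta_0 .
\end{equation}
If $r>0$, then $b$ is a nonzero constant. Applying $\pa_z\pa_\chi$ to \eqref{slow}, we obtain for the Lie derivative
\begin{equation}\label{lie}
\mathcal L_{Y_*}\omega=0\ \text{ if } r<\ord\eps,\qquad
\mathcal L_{Y_*}\omega=c\,\omega,\ c\in\C\setminus\{0\},\ \text{ if } r=\ord\eps .
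\end{equation}

\subsection{Trivial holonomy}

\begin{proposition}\label{trivial}
If the holonomy is trivial, there is no exponential symmetry along $X$.
\end{proposition}

\begin{proof}
Choose the charts so that all changes have $g_0(w)=w$. The hypersurfaces $\im W=\varphi_0(z,\bar z)$ are then glued by the maps $W\mapsto W+h(z,0)$ into a CR-manifold $N$. It is a principal $\R$-bundle over $X$, and the generator $T=\pa/\pa\re W$ is an infinitesimal automorphism. Let $\vartheta$ be the real $1$-form that vanishes on the complex tangent planes and has $\vartheta(T)=1$. Then $d\vartheta$ is a nonzero constant multiple of the pull-back of $\omega$. The bundle has a smooth section, so $\omega$ is exact. Consequently \emph{$\omega$ changes sign on $X$.}

\smallskip
\emph{Case 1: $k=m-1$.} Let $c=\eps(0)\neq0$. The constant term of \eqref{tangency} says that
\[
e^{cW}(\xi_0\pa_z+\eta_0\pa_W)+e^{c\overline W}(\tilde\xi_0\pa_{\bar z}+\tilde\eta_0\pa_{\overline W})
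\]
is tangent to $N$. This field is globally defined, because a change of chart multiplies $e^Q$ by $e^{ch(z,0)}(1+o(1))$. It is an eigenvector of $\operatorname{ad}T$ with eigenvalue $c$ in the complexified automorphism algebra.

We claim that $c$ is real. Since $\omega$ changes sign, $N$ has a point of odd type $\ell\geq3$. Let $\mathfrak g$ be the local automorphism algebra there. Its orbit lies in the Levi-degenerate set, so $\dim\mathfrak g\leq3$ by (P3). If $\dim\mathfrak g\leq2$, all adjoint eigenvalues are real. If $\dim\mathfrak g=3$, the generator of the isotropy acts on $\mathfrak g$ with eigenvalue $0$ and two of the eigenvalues $1,1,\ell$. The sum of these two is not an eigenvalue, so the corresponding plane is an abelian ideal. Thus $\mathfrak g$ is triangular over $\R$, and the claim follows.

Taking the real or imaginary part, we get a nonzero real infinitesimal automorphism $U$ of $N$ with $[T,U]=cU$. Put $a=\vartheta(U)$ and $U'=U-aT$. Then $Ta=ca$. The form $\mathcal L_U\vartheta$ is a multiple of $\vartheta$, and evaluation on $T$ gives $\mathcal L_U\vartheta=ca\,\vartheta$. Hence
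\begin{equation}\label{contact}
\iota_{U'}d\vartheta=ca\,\vartheta-da,\qquad Ua=ca^2,\qquad [U,U']=ca\,U' .
\end{equation}
In particular $a\not\equiv0$. Locally $a=e^{c\re W}a_0(z,\bar z)$ with $a_0$ real-analytic. Let $X'\subset X$ be the dense open set where $a_0\neq0$, and let $J$ denote the complex structure. The objects
\[
Z=\frac{U'}{ca},\qquad \mathcal N=d\vartheta(Z,JZ)
\]
are $T$-invariant and descend to $X'$. By \eqref{contact}, and since $U$ preserves $J$, we have $U\mathcal N=(3ca-2ca)\mathcal N$. Therefore, on $X'$,
\[
Z\mathcal N=\mathcal N,\qquad \iota_Zd\vartheta=\vartheta-\frac{da}{ca},\qquad \mathcal L_Z\omega=\omega .
\]

The form $\iota_Zd\vartheta$ differs from $-da_0/(ca_0)$ by a smooth form on $\Delta$. By the \L ojasiewicz gradient inequality, its norm tends to infinity at $X\setminus X'$. Since $\omega$ is bounded, $|\mathcal N|\geq\mathrm{const}\cdot|\iota_Zd\vartheta|^2$, so $|\mathcal N|\to\infty$ there as well. But along a trajectory of $Z$ the function $\mathcal N$ is a multiple of $e^t$. Hence no trajectory leaves $X'$ in finite time, and $Z$ is complete. Its flow multiplies $|\omega|$ by $e^t$, which contradicts $0<\int_{X'}|\omega|<\infty$.

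\smallskip
\emph{Case 2: $k<m-1$.} Now the transition functions of $L$ equal $1$, and $Y_*$ is a global vector field. The second alternative in \eqref{lie} is impossible, because the flow of $\re(Y_*/c)$ would expand $|\omega|$. So the real and imaginary parts of $Y_*$ generate holomorphic automorphisms of $X$ that preserve $\omega$.

The group of such automorphisms is compact. This is clear for a torus, and for the Riemann sphere it holds because a divergent sequence of M\"obius maps concentrates $|\omega|$ at a point. The group is not transitive, since $\omega$ changes sign. So its identity component is a circle. The complement of the fixed points of this circle is covered by $\C/\Z$, with a coordinate $z=x+iy$ in which $Y_*$ is a constant multiple of $\pa_x$. Then $\omega=\rho(y)\,dx\wedge dy$, and $\rho$ changes sign on $\R$.

Consider a thin annulus $|y|<y_0$. It is Stein, so its formal neighborhood is a product. Since the changes of $w$ are trivial modulo $w^m$, we get a formal adapted chart over the whole annulus, and \eqref{slow} holds in it. The difference between $\varphi_0$ and its average in $x$ is the imaginary part of a single-valued holomorphic function. We can therefore arrange that $\varphi_0=\varphi_0(y)$. Then $\pa_z\theta_0=-\pa_\chi\theta_0=\varphi_0'$. Moreover $\xi_0=\tilde\xi_0$ is a constant, and the formula for $b$ shows that $\eta_0=\tilde\eta_0$ is a constant. These two constants are not both zero.

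Treat $\tau$ as a parameter in \eqref{slow}. The leading coefficients of $\xi$ and $\tilde\xi$ are nonzero constants. So formal periodic changes of $z$ and of $\chi$, equal to the identity at $\tau=0$, bring $Y$ to the form $\alpha(\tau)\pa_z+\tilde\alpha(\tau)\pa_\chi$. They preserve the shape of \eqref{slow}. Now average over the translations $(z,\chi)\mapsto(z+x,\chi+x)$. The averages of $\eta$ and $\tilde\eta$ depend only on $\tau$, and the average $\theta^{\rm av}$ of $\theta$ depends only on $z-\chi$ and $\tau$. We get
\[
(\alpha-\tilde\alpha)\,\pa_z\theta^{\rm av}=C(\tau)+2i\eps\,\varphi_0\,(\eta_0-\xi_0\varphi_0')+o(\eps).
\]
Here $\pa_z\theta^{\rm av}=\varphi_0'+o(1)$ and $\varphi_0'$ is not constant. So $\alpha-\tilde\alpha$ and $C$ are $O(\eps)$, and
\begin{equation}\label{moebius}
(c_1+2i\xi_0\varphi_0)\,\varphi_0'=c_2+2i\eta_0\varphi_0
\end{equation}
for some constants $c_1,c_2$.

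The function $\varphi_0''$ is a multiple of $\rho$, so $\varphi_0$ and \eqref{moebius} extend analytically to all $y\in\R$. The two affine functions of $\varphi_0$ in \eqref{moebius} are not both zero. They are not proportional, since $\varphi_0'$ is not constant. Hence $\varphi_0'=\mu(\varphi_0)$ for a M\"obius transformation $\mu$. A nonconstant solution of an autonomous scalar equation is strictly monotone. So $\varphi_0'$ is injective on $\R$, hence monotone, and $\rho$ does not change sign. This is a contradiction.
\end{proof}

\subsection{The elliptic case}

\begin{proposition}\label{elliptic}
If there is an exponential symmetry along $X$, then $X$ is an elliptic curve with trivial normal bundle and finite Ueda type, $M$ is generically spherical, and $Q$ is purely imaginary on the real axis.
\end{proposition}

\begin{proof}
By Proposition \ref{trivial} the holonomy is nontrivial. By Lemma \ref{genus}, $X=\C/\Gamma$ for a lattice $\Gamma$. Write the holonomy as
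\[
g_\gamma(w)=w+c_\gamma w^{j+1}+\dots,\qquad \gamma\in\Gamma,
\]
where $1\leq j\leq m-2$ and $c:\Gamma\to\R$ is a nonzero homomorphism. Since $Q\circ g_\gamma-Q$ is bounded, $k\leq j<m-1$. If $q$ is the coefficient of $w^{-j}$ in $Q$, this difference tends to $-jqc_\gamma$.

\emph{Step 1: the form of $V$.} The normal bundle is trivial, and the $j$-th Ueda class is, up to sign, the image of $c$ in $H^1(X,\mathcal O)$. It is nonzero because $c$ is real. So the Ueda type is $j$. By \cite{LTT}, the formal neighborhood of $X$ is then the quotient of that of $\C\times\{0\}$ by two maps
\[
(z,w)\mapsto(z+1,w),\qquad (z,w)\mapsto(z+\kappa(w),\psi(w)),
\]
with $\psi\neq\mathrm{id}$ tangent to the identity. It carries two closed formal meromorphic $1$-forms $\Omega_1,\Omega_2$, such that their poles and the divisor of $\Omega_1\wedge\Omega_2$ are supported on $X$. A form in their span is determined by its periods on $\Gamma$. We call these forms, and the dual vector fields, \emph{constant}.

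Every global formal Laurent series in $w^{1/n}$ is constant. Indeed, in the above coordinates its first nonconstant coefficient would be an entire function with period $1$ and constant increment along $\kappa(0)$, which is impossible. And a $\psi$-invariant series in $w^{1/n}$ alone is constant.

If $\Omega_i(V)\neq0$, its leading coefficient is a section of a line bundle of degree zero, so it has no zeros. Hence the ratio of the two functions $\Omega_i(V)$, and the coefficients of $d\log\Omega_i(V)$ in the coframe $\Omega_1,\Omega_2$, are global Laurent series. So they are constant. Thus
\[
V=e^{\ell}E,\qquad\text{and similarly}\qquad \wt V=e^{\tilde\ell}\wt E,
\]
where $E,\wt E,d\ell,d\tilde\ell$ are constant and the periods of $d\ell,d\tilde\ell$ lie in $2\pi i\Z$.

\emph{Step 2: the exponent is imaginary.} Return to adapted charts, on the universal cover of $X$. There $\ell=Q(w)+\lambda'\log w+\ell_0(z)+o(1)$. The entire function $\ell_0$ has constant increments, so $\ell_0=\beta z+\mathrm{const}$. In the same way $\tilde\ell_0=\tilde\beta\chi+\mathrm{const}$. The periods are
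\[
-jqc_\gamma+\beta\gamma\in2\pi i\Z,\qquad -jqc_\gamma+\tilde\beta\bar\gamma\in2\pi i\Z .
\]
Taking real parts gives $\tilde\beta=\bar\beta$, and shows that $\beta=0$ exactly when $\re q=0$.

Suppose $\beta\neq0$. The deck transformation $\gamma$ multiplies the function $b$ of \eqref{slow} by $e^{\beta\gamma}$, so $b$ is not a nonzero constant. Hence $r=0$. The functions $\xi_0,\tilde\xi_0$ have the same multiplier, so they are constant multiples of $e^{\beta z}$ and $e^{\bar\beta\chi}$. By \eqref{lie}, $\omega$ is invariant under $\re(c_0e^{\beta z}\pa_z)$ for some $c_0\neq0$. In the coordinate $\zeta=-e^{-\beta z}/(c_0\beta)$ this field is a real translation. Over the half-plane $\im\zeta>0$, the density of $\omega$ in the coordinate $z$ therefore has the form $|\zeta|^2\rho(\im\zeta)$. This density is doubly periodic in $z$, hence bounded. So $\rho=0$, a contradiction.

Thus $\beta=0$, and $d\ell$ and $d\tilde\ell$ have the same imaginary periods. Consequently $d\tilde\ell=-d\bar\ell$, and we may take $\tilde\ell=-\bar\ell$. Comparing polar parts gives $\bar Q=-Q$. Since $Q$ is the polar part of $\ell$, it contains only integer powers. So $Q$ is imaginary on the real axis.

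\emph{Step 3: sphericity.} Write $\wt E=\bar E'$. Since $M$ is real, the conjugate of our symmetry is again tangent to $M^\C$, and so is the bracket of the two. With $\alpha=d\ell(E)$ and $\alpha'=d\ell(E')$, these three fields are
\begin{equation}\label{three}
e^\ell E+e^{-\bar\ell}\bar E',\qquad e^{-\ell}E'+e^{\bar\ell}\bar E,\qquad
-\alpha E'-\alpha'E+\bar\alpha'\bar E+\bar\alpha\bar E' .
\end{equation}
Let $\vartheta$ be a conormal form of $M^\C$. Put $A=\vartheta(E)$, $A'=\vartheta(E')$ and $P=e^{\ell+\bar\ell}$, all restricted to $M^\C$. Tangency of \eqref{three} gives
\begin{equation}\label{conormal}
\vartheta(\bar E')=-PA,\qquad \vartheta(\bar E)=-A'/P,\qquad (\alpha P+\bar\alpha')A'+P(\alpha'+\bar\alpha P)A=0 .
\end{equation}

We use twice that $M$ is Levi-nonflat. First, no nonzero field in $(z,w)$ alone is tangent to $M^\C$, so $A\neq0$. Second, a function on $M^\C$ that depends only on $(z,w)$ and also only on $(\chi,\tau)$ is constant, so $P$ is not constant. If $E'=c_0E$, then \eqref{conormal} would give $P^2=|c_0|^2$. So $E,E'$ are independent, and $(\alpha,\alpha')\neq0$.

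It follows from \eqref{conormal} that, after rescaling, the coefficients of $\vartheta$ in a constant coframe are polynomials in $P$. Complete $\sigma_0=d\ell+d\bar\ell$ to a constant coframe and write
\[
\vartheta=\mu(P)\sigma_0+\sigma(P),
\]
where $\sigma$ involves only the other three forms. Since $M^\C$ is an integral hypersurface of $\vartheta$, the form $\vartheta\wedge d\vartheta=-P\,\sigma_0\wedge\sigma(P)\wedge\sigma'(P)$ vanishes along it. As $P$ is not constant, $\sigma\wedge\sigma'$ is the zero polynomial. So $\sigma(P)$ is a multiple of one constant form $\sigma_1$. The constant fields annihilated by $\sigma_0$ and $\sigma_1$ are tangent to $M^\C$, and they form a space of dimension at least two.

Together with the first two fields in \eqref{three}, we have four formal symmetries. They are linearly independent over $\C$, since their exponential factors are $1,1,e^Q,e^{-Q}$. Symmetries solve a linear differential system of finite type on $M^\C$ with convergent meromorphic coefficients. In a differential field whose constants are $\C$, such a system has no more independent solutions than it has holomorphic ones at a generic point. So the automorphism algebra of $M$ at a generic point has dimension at least four, and (P2) applies.
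\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $m=1$ is \cite{E}. If $m\geq2$ and $H$ is not analytic, Propositions \ref{exists} and \ref{elliptic} apply to $X$ or to a double cover of it. They show that $M$ is generically spherical and that $X$ is of Serre type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $H$ be a smooth automorphism whose Taylor series at some point is that of the identity. The set of such points is closed, so it suffices to show that it is open. At a point of finite type this follows from \cite{BJT}. A point of infinite type lies on a compact connected curve $X$. The coefficients of the expansion of $H$ in $w$ are holomorphic on $X$, so $H$ is formally the identity along all of $X$. If $H$ were not analytic near $X$, then $m\geq2$, and Proposition \ref{exists} would give a symmetry with $e^Q\to0$ on a real half-line. But $|e^Q|=1$ there by Proposition \ref{elliptic}. So $H$ is analytic near $X$, and is the identity there.
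\end{proof}

\section{Non-analytic maps between closed CR-manifolds}

\subsection{Dimension three}

\begin{proof}[Proof of Theorem \ref{example}]
Put $s=1/w$ and $\sigma=1/\tau$. For $a\geq0$ let
\[
A(s)=\frac{d}{ds}\bigl(s^{1/2}e^{is}\bigr)+a\,s^{-5/2}e^{is},\qquad
\wt A(s)=\frac{d}{ds}\bigl(s^{1/2}e^{-is}\bigr)+a\,s^{-5/2}e^{-is},
\]
with the same branch of the square root in both. For large $t,r$ at bounded distance from each other, the product $A(t)\wt A(r)$ does not depend on the branch. Define
\[
I(\sigma,s)=s^2-\sigma^2+2i\int_\sigma^s\!\!\int_\sigma^tA(t)\wt A(r)\,dr\,dt .
\]

\emph{Step 1: a hypersurface along $\C\times\{0\}$.} Consider the equation
\begin{equation}\label{Ma}
z-\chi+I(\sigma,s)=0 .
\end{equation}
For $s=\sigma+\tau D$, the function $I=2D+i\tau D^2+O(\tau^2)$ is holomorphic in $(\tau,D)$ near $\{0\}\times\C$. Solving for $D$, we see that \eqref{Ma} defines the holomorphic hypersurface
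\begin{equation}\label{Ma2}
w=\tau+\tfrac12\tau^3(z-\chi)+\tfrac i8\tau^4(z-\chi)^2+O(\tau^5).
\end{equation}

On each sector $\Sigma_\pm=\{|\arg(\pm s)|<\pi/4,\ |s|\gg1\}$ take the primitives
\[
F=s^{1/2}e^{is}+a\int_{i\infty}^st^{-5/2}e^{it}dt,\qquad
\wt F=s^{1/2}e^{-is}+a\int_{-i\infty}^st^{-5/2}e^{-it}dt
\]
of $A$ and $\wt A$. They equal $s^{1/2}e^{is}(1+O(s^{-3}))$ and $s^{1/2}e^{-is}(1+O(s^{-3}))$. Hence $2s+2iA\wt F=i+O(s^{-2})$. Let $G=is+O(s^{-1})$ be the primitive of this function, and put $\wt G=G-2iF\wt F$. Integration by parts shows that all these remainders have asymptotic series in $1/s$, which are the same on $\Sigma_+$ and $\Sigma_-$.

On $\Sigma_\pm$ we have $\wt F=\pm\bar F$. Also $\wt G=\bar G$, since both are primitives of $2s-2i\wt AF$ of the form $-is+O(s^{-1})$. Differentiation in $s$ shows that
\begin{equation}\label{I}
I(\sigma,s)=G(s)-\wt G(\sigma)-2iF(s)\wt F(\sigma).
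\end{equation}
Therefore, over $\Sigma_\pm$, equation \eqref{Ma} is the complexified pull-back of the quadric $\im\zeta_2=\pm|\zeta_1|^2$ under the map
\begin{equation}\label{dev}
(\zeta_1,\zeta_2)=\bigl(F(s),\,z+G(s)\bigr).
\end{equation}
In particular \eqref{Ma2} satisfies the reality condition on a sector, hence everywhere. It defines a real-analytic hypersurface
\[
v=\tfrac12u^3\im z-\tfrac14u^4(\im z)^2+O(u^5).
\]
Its Levi form is $u^4$ times a nonvanishing function, so it is pseudoconvex and Levi-nonflat.

\emph{Step 2: the lattice.} Divide the equation $\int_s^{s+\delta}A(t)\,dt=0$ by $s^{1/2}e^{is}$. It becomes holomorphic in $(w,\delta)$, and at $w=0$ it reads $e^{i\delta}-1=0$. So it has a holomorphic solution $\delta(w)$ with $\delta(0)=2\pi$. On both sectors $F(s+\delta)=F(s)$, and \eqref{I} gives
\[
I(s,s+\delta)=G(s+\delta)-G(s)\longrightarrow2\pi i .
\]
The left side is meromorphic in $w$, so it is holomorphic at $w=0$. We obtain two commuting biholomorphisms near $\C\times\{0\}$:
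\[
(z,s)\mapsto(z+1,s),\qquad (z,s)\mapsto\bigl(z-I(s,s+\delta),\,s+\delta\bigr).
\]
The first adds $1$ to $\zeta_2$, and the second leaves \eqref{dev} unchanged. So both preserve the hypersurface. The quotient is a germ $M_a'$ of a real-analytic hypersurface along the elliptic curve $X=\C/(\Z+2\pi i\Z)$.

\emph{Step 3: smooth equivalence.} We now show the parameter as a subscript, so that $F_0=s^{1/2}e^{is}$ and $G_0=is$. On each sector define $H_a(z,s)=(z',s')$ by
\[
F_0(s')=F_a(s),\qquad s'=s+O(s^{-3}),\qquad z'+is'=z+G_a(s).
\]
This map intertwines the maps \eqref{dev} and the two lattice actions. The functions $s'-s$ and $z'-z$ have asymptotic series in $w$ without constant term, the same on both sectors. Extended by the identity on $X$, the map $H_a$ is therefore a smooth CR-diffeomorphism $M_a'\to M_0'$. It is analytic outside $X$.

\emph{Step 4: closing up.} Consider the open solid tori
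\[
B_\pm=\{\im\zeta_2=\pm|\zeta_1|^2\}\big/(\zeta_2\sim\zeta_2+1).
\]
On $M_0'$, for $z=x+iy$ in a bounded set, we have $\im s=O(u)$. So \eqref{dev} takes the form
\[
\im\zeta_2=\re s+y,\qquad \arg\zeta_1=\re s+\mathrm{const}+O(u),\qquad \re\zeta_2=x+O(u).
\]
Thus it maps the half $\{\pm u>0\}$ of $M_0'$ to the end of $B_\pm$ by a local diffeomorphism, proper near that end. It sends the two generators of the lattice to generators of the fundamental group of the end. Hence it is an analytic CR-diffeomorphism of ends.

Attaching $B_+$ and $B_-$ to $M_0'$, we obtain a closed pseudoconvex real-analytic CR-manifold $M_0$. The two meridians correspond to the same cycle of $X$, so $M_0\cong S^2\times S^1$. Let $M_a$ be obtained by attaching $B_\pm$ to $M_a'$ through $H_a$. Then $H_a$ extends by the identity of $B_\pm$ to a smooth CR-diffeomorphism $M_a\to M_0$.

\emph{Step 5: analytic inequivalence.} Let $\Theta:M_a\to M_b$ be an analytic CR-diffeomorphism. It preserves the Levi-degenerate set $X$, so it maps $B_+$ to $B_+$ or $B_-$. Its lift to the quadrics is projective by the Poincar\'e--Alexander theorem \cite{Al}, and it fixes the point at infinity. So it acts by $\zeta_1\mapsto c\zeta_1+c'$. Since it conjugates the translation $\zeta_2+1$ to $\zeta_2\pm1$, we have $|c|=1$.

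Near a point of $X$, the map $\Theta$ extends to a biholomorphism $(z,s)\mapsto(z',s')$, and
\begin{equation}\label{stokes}
F_b(s')=cF_a(s)+c' .
\end{equation}
Hence $s'=\psi(s)$ depends only on $s$ and has a simple pole at infinity. The relation $A_b(\psi)\psi'=cA_a$ continues around infinity. It shows that $e^{i(\psi-s)}$ has polynomial growth in all directions, so $\psi=s+O(1)$. Letting $s\to i\infty$ in \eqref{stokes} gives $c'=0$.

Continuation once around infinity takes $F_a$ to $-F_a+aC$. Here $C$ is the integral of $t^{-5/2}e^{it}$ over a loop that starts and ends at $i\infty$ and encircles $0$. By Hankel's formula, $C$ is a nonzero multiple of $1/\Gamma(5/2)$. So \eqref{stokes} gives $b=ca$, and therefore $a=b$.
\end{proof}

\subsection{Dimension seven}

\begin{proof}[Proof of Theorem \ref{seven}]
Regard $G=SL_2(\C)$ as a real Lie group, and let $\Gamma\subset G$ be a cocompact lattice. The complexified Lie algebra is the sum of two commuting copies of $\mathfrak{sl}_2$, with standard bases $e_j,f_j,h_j$, $j=1,2$. Conjugation exchanges the two copies. We view these elements as left-invariant vector fields on $\Gamma\backslash G$. On $N=(\Gamma\backslash G)\times\R$, with coordinate $t$ on $\R$, put
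\[
T^{0,1}N=\langle e_1-\pa_t,\ f_2,\ h_2\rangle,\qquad T^{1,0}N=\langle e_2-\pa_t,\ f_1,\ h_1\rangle .
\]
This is an integrable CR-structure of hypersurface type. The relations $[h_j,e_j]=2e_j$ show that its Levi form has rank two, with kernel spanned by $f_1$. The bracket $[e_1-\pa_t,f_1]=h_1$ lies outside the sum of this kernel and $T^{0,1}N$. So $N$ is $2$-nondegenerate, and hence holomorphically nondegenerate.

Let $\xi=(h_1+h_2)/2$. On the end $\pm t\gg1$ use the coordinates $s=\log|t|$ and $g'=g\exp(s\xi)$. In them $e_1$ becomes $e^{-s}e_1$, and $\pa_t$ becomes $\pm e^{-s}(\pa_s+\xi)$. With $u=s^{-1/2}$ we get
\[
T^{0,1}N=\bigl\langle e_1\mp\xi\pm\tfrac12u^3\pa_u,\ f_2,\ h_2\bigr\rangle .
\]
These fields and their conjugates remain independent at $u=0$. They define a real-analytic CR-structure for all small real $u$, invariant under $u\mapsto-u$. We can therefore join two copies of $N$ along both ends. The result is a closed, connected, real-analytic CR-manifold $M\cong(\Gamma\backslash G)\times S^1$. It is holomorphically nondegenerate, because this property propagates on connected real-analytic manifolds \cite{BER}.

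The translation $t\mapsto t+1$ is an automorphism of $N$. At the ends it changes $s$ by the flat function $\kappa=\log(1\pm e^{-1/u^2})$, and it multiplies $g'$ by $\exp(\kappa\xi)$. So it agrees with the identity to infinite order at $u=0$. Taking this translation on one copy of $N$ and the identity on the other gives the required automorphism of $M$.
\end{proof}

\end{document}
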